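\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cent}{Cent}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\IT}{\mathbb{T}}
\newcommand{\IK}{\mathbb{K}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
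\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Rigidity of outer automorphism groups]{Rigidity of outer automorphism groups of simple C*-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We reconstruct a simple $C^*$-algebra from its outer automorphism group. For unital, separable, simple, infinite-dimensional $C^*$-algebras $A$ and $B$, every Borel isomorphism $\Out(A)\to\Out(B)$ is implemented by a unique Morita equivalence of $A$ with $B$ or with its opposite. No nuclearity or classifiability is assumed. Whether the same holds for all abstract isomorphisms is independent of ZFC: it is true after adding more than continuum many Cohen reals, whereas the continuum hypothesis gives $\Out(A)$ as many as $2^{\aleph_1}$ automorphisms. As an application, we compute the Borel automorphisms of the outer automorphism groups of the Cuntz algebras, the $p$-adic ring $C^*$-algebras and $\CQ_\N$.
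\end{abstract}

\maketitle
{\hypersetup{linkcolor=black}\tableofcontents}

\section{Introduction}
The automorphisms of the Cuntz algebras $\CO_n$ have been studied for almost as long as the algebras themselves, see \cite{Cun} and the survey \cite{ACR}. In \cite{ACRS}, Aiello, Conti, Rossi and Stammeier carried this programme over to boundary quotients of right LCM semigroups, with the aim of comparing their symmetries with those of $\CO_n$. They describe several distinguished groups of automorphisms and prove that many of their elements are outer. Any such comparison leads to a general problem: how much of a simple $C^*$-algebra $A$ is visible in the group $\Out(A)=\Aut(A)/\Inn(A)$?

For groups that contain the inner symmetries, there are good answers. Unitary groups are complete invariants for large classes of $C^*$-algebras, see \cite{ABG,CR,FR}. Dadarlat expressed the homotopy groups of $\Aut(A)$ in terms of KK-theory for Kirchberg algebras \cite{Dad}. Very recently, Aiello proved that the abstract group $\Aut(\CO_n)$ determines $n$, by recognizing $\Inn(\CO_n)$ as its minimal normal subgroup \cite{Ai}. These arguments use either the unitaries or the topology, and $\Out(A)$ retains neither. For instance, the quotient topology of $\Out(\CO_n)$ is indiscrete, and Conti has just shown that this group is simple \cite{Co}. We know of no earlier theorem that reconstructs $A$ from $\Out(A)$.

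Call an isomorphism $\Phi\colon\Out(A)\to\Out(B)$ \emph{Borel} if its graph
\[E_\Phi\doteq\{(\alpha,\beta)\in\Aut(A)\times\Aut(B)\mid \Phi[\alpha]=[\beta]\}\]
is a Borel set for the point-norm topologies. This is the usual notion of a definable map between quotient structures, compare \cite{FGVV,BLP}. We prove the following for all unital, separable, simple, infinite-dimensional $C^*$-algebras $A$ and $B$.
\begin{enumerate}[(a)]
\item Every Borel isomorphism $\Out(A)\to\Out(B)$ is implemented by a unique Morita equivalence of $A$ with $B$ or with $B^{\rm op}$, see Theorem~\ref{thm:Borel}.
\item After adding more than continuum many Cohen reals to any model of ZFC, every abstract isomorphism $\Out(A)\to\Out(B)$ is Borel, and hence of this form, see Theorem~\ref{thm:Cohen}.
\item Under the continuum hypothesis, $\Out(A)$ has $2^{\aleph_1}$ automorphisms that are not Borel, see Theorem~\ref{thm:CH}.
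\end{enumerate}
Statement (a) is a theorem of ZFC. It applies equally to Kirchberg algebras, UHF algebras, irrational rotation algebras and reduced $C^*$-algebras of free groups. Statements (b) and (c) show that ZFC does not decide whether its only hypothesis can be removed. They parallel the theorems of Farah \cite{Fa1} and Phillips--Weaver \cite{PW} on the Calkin algebra. The role of Cohen reals may be contrasted with the case of $\mathcal{P}(\N)/{\rm Fin}$, where they produce non-trivial automorphisms, see \cite{BD}.

The link between $\Out(A)$ and $A$ is the central sequence algebra $F(A)$. In Section~\ref{sec:commutant} we recover $A$, in any irreducible representation, as the commutant of $F(A)$, with a distance estimate. This rests on ideas from the bicommutant theorems of Hadwin \cite{Had} and Farah \cite{Fa2}, and from the work of Kishimoto, Ozawa and Sakai on pure states \cite{KOS}. Section~\ref{sec:local} is the analytic core. There we show that an isomorphism $F(A)\to F(B)$ comes from an equivalence bimodule as soon as it is given by applying one map $A\to B$, however irregular, to every term of a sequence, see Theorem~\ref{thm:local}.

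In Section~\ref{sec:Borel} we use Baire category to extract such an isomorphism from a Borel isomorphism of outer automorphism groups. The passage from unitary groups to algebras goes through Lie algebras, as in \cite{CR,FR}. Section~\ref{sec:abstract} deals with abstract isomorphisms. Its main point is that, in a Cohen extension, an automorphism of $\Out(A)$ is determined by its values on the ground model.

Finally, Section~\ref{sec:boundary} returns to boundary quotients. Among other things, we find that the Borel automorphisms of $\Out(\CO_n)$ modulo the inner ones form the group $(\Z/(n-1)\Z)^\times\times\Z/2\Z$, see Corollary~\ref{cor:integral}. One question that we do not settle is recorded in Remark~\ref{rem:open}.

\section{Preliminaries and Notations}\label{sec:prelim}
Throughout, $A$ and $B$ are unital, separable, simple, infinite-dimensional $C^*$-algebras. Their irreducible representations are faithful and contain no non-zero compact operators. We write $\IK$ for the compact operators, $A_1$ for the closed unit ball of $A$, and $\N=\{1,2,\ldots\}$. The group $\Aut(A)$ is Polish in the point-norm topology. We always give $\Inn(A)=\CU(A)/\IT$ the Polish topology coming from the norm of $A$. Its inclusion into $\Aut(A)$ is continuous, and so is a Borel isomorphism onto a Borel subgroup.

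The conjugate algebra $\overline{B}$ is $B$ with the conjugate scalar multiplication. It is isomorphic to $B^{\rm op}$, and it has the same unitaries and the same automorphisms as $B$.

We fix a free ultrafilter $\omega$ on $\N$ and a dense sequence $(a_i)$ in $A_1$. For $x$ in a $C^*$-algebra containing $A$, put
\[\nu(x)\doteq\sup_i 2^{-i}\|[x,a_i]\|.\]
A bounded sequence $(c_n)$ in $A$ is \emph{central} if $\lim_\omega\nu(c_n)=0$. The classes of central sequences in the ultrapower $A_\omega$ form the algebra $F(A)\doteq A'\cap A_\omega$, on which $\Out(A)$ acts. We often denote a sequence and its class by the same symbol. If $A\subset\CL(H)$, then $A_\omega\subset\CL(H)_\omega$ acts faithfully on the Hilbert space ultrapower $H_\omega$. We have
\begin{equation}\label{eq:cross}
\|ac\|=\|a\|\,\|c\|\quad\text{for all }a\in A,\ c\in F(A).
\end{equation}
Indeed, we may assume $c\geq0$, and then $C^*(A,c)\cong A\otimes C^*(1,c)$ because $A$ is simple.

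\begin{remark}\label{rem:log}
Let $h,k$ be self-adjoint elements whose spectra have diameter less than $\pi$. If $e^{ih}\in\IT e^{ik}$, then $h-k\in\R$, as one sees by taking a suitable branch of the logarithm. If the two spectra also have the same maximum, then $h=k$. In particular, if $\alpha\in\Aut(A)$ moves a positive contraction $h\in F(A)$, then $\alpha(e^{ih})\notin\IT e^{ih}$.
\end{remark}

\begin{definition}
A $*$-isomorphism $\sigma\colon F(A)\to F(B)$ is \emph{local} if there is a map $s\colon A_1\to B_1$ such that $\sigma((c_n)_n)=(s(c_n))_n$ for every central sequence $(c_n)$ in $A_1$. We may and do assume that $s(0)=0$ and $s(1)=1$.
\end{definition}

Let $X$ be a $B$--$A$ equivalence bimodule. There is a unique isomorphism $\sigma_X\colon F(A)\to F(B)$ with $\sigma_X(c)x=xc$ in $X_\omega$ for all $x\in X$, compare \cite{Kir}. It is local: choose $x_1,\ldots,x_m\in X$ with $\sum_i{}_B\langle x_i,x_i\rangle=1$, and take $s(c)=\sum_i{}_B\langle x_ic,x_i\rangle$. Clearly $\sigma_{X\otimes Y}=\sigma_X\sigma_Y$.

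For $\alpha\in\Aut(A)$, let $X_\alpha$ be $A$ with the right action twisted by $\alpha$, so that $\sigma_{X_\alpha}=\alpha|_{F(A)}$. The map $\alpha\mapsto X_\alpha$ embeds $\Out(A)$ into the Picard group $\Pic(A)$, see \cite{BGR}. We say that $X$ \emph{implements} an isomorphism $\Phi\colon\Out(A)\to\Out(B)$ if
\[X\otimes_AX_\alpha\cong X_\beta\otimes_BX\quad\text{for all }(\alpha,\beta)\in E_\Phi.\]

Our supply of outer automorphisms comes from infinite products of inner ones, as in \cite{AP,JPh}. A sequence $(u_n)$ in $\CU(A)$ is \emph{fast} if $\|[u_n,x]\|\leq4^{-n}$ for $x\in\{a_1,\ldots,a_n,u_1,\ldots,u_{n-1}\}$. Every central sequence of unitaries has a fast subsequence with indices in any prescribed member of $\omega$. For a bounded sequence $p\in\Z^\N$, put
\[U_{p,N}\doteq u_1^{p_1}\cdots u_N^{p_N},\qquad \gamma_p=\gamma^u_p\doteq\lim_{N\to\infty}\Ad U_{p,N}.\]
We write $\gamma_I$ when $p$ is the indicator function of $I\subset\N$.

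\begin{lemma}\label{lem:fast}
Let $(u_n)$ and $(v_n)$ be fast, and let $\alpha\in\Aut(A)$.
\begin{enumerate}[(i)]
\item Each $\gamma_p$ is an automorphism, and $\gamma_p\gamma_q=\Ad(w_{p,q})\gamma_{p+q}$ for some $w_{p,q}\in\CU(A)$. Both $\gamma_p$ and $w_{p,q}$ depend continuously on $p,q\in\{-L,\ldots,L\}^\N$, for every $L$.
\item If $\sum_{n\in I}\|\alpha(u_n)-v_n\|<\infty$, then $[\alpha\gamma_I^u\alpha^{-1}]=[\gamma_I^v]$.
\item If $Y\subset\N$ is infinite and $[\alpha]$ commutes with $[\gamma_I^u]$ for all $I\subset Y$, then $\dist(\alpha(u_n),\IT u_n)\to0$ as $n\to\infty$ in $Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) For fixed $i$, the successive differences of the three sequences $U_{p,N}a_iU_{p,N}^*$, $U_{p,N}^*a_iU_{p,N}$ and $U_{p,N}U_{q,N}U_{p+q,N}^*$ are $O(L^2N4^{-N})$. So all three converge uniformly in $p$ and $q$. Let $w_{p,q}$ be the limit of the third.

(ii) If $U_N$ and $V_N$ are the partial products for $\gamma^u_I$ and $\gamma_I^v$, then $\alpha(U_N)V_N^*$ converges in norm.

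(iii) Let $\eps>0$. As $w$ runs through a countable dense subset of $\CU(A)$, the closed sets $\{I\subset Y\mid\|\alpha\gamma_I\alpha^{-1}-\Ad(w)\gamma_I\|\leq\eps\}$ cover $2^Y$. By Baire's theorem, one of them contains a finite set $I$ together with $I\cup\{n\}$ for all large $n\in Y$. For these $n$ we get $\|\Ad\alpha(u_n)-\Ad u_n\|\leq2\eps$. It remains to note that $\|\Ad w-\id\|$ dominates the diameter of the spectrum of a unitary $w$, by Kaplansky's theorem in an irreducible representation.
\end{proof}

\section{The commutant of the central sequence algebra}\label{sec:commutant}
In this section and the next, $A\subset\CL(H)$ is an irreducible representation, $\xi\in H$ is a unit vector, and $\varphi$ is the corresponding pure state. We regard $\CL(H)$ as a direct summand of $A^{**}$. A state $\psi$ of $A$ induces a state $\psi_\omega$ of $F(A)$.

\subsection{A distance formula}
We begin with a standard convexity argument.

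\begin{lemma}\label{lem:transfer}
Let $x\in A^{**}$ be a contraction, $\Gamma\subset\Aut(A)$ a finite set of automorphisms fixing $x$, and $\eps>0$. Then $x$ lies in the $\sigma$-strong closure of
\[\{c\in A_1\mid\nu(c)<\nu(x)+\eps,\ \|\gamma(c)-c\|<\eps\text{ for }\gamma\in\Gamma\}.\]
If $x$ is positive, the elements $c$ can be taken positive.
\end{lemma}
\begin{proof}
Only finitely many $a_i$ matter. So the conditions on $c$ take the form $\|Dc\|<1$, where $D\colon A\to A^m$ is a bounded linear map, $A^m$ has the maximum norm, and $\|D^{**}x\|<1$. Let $S$ be the set of (positive) contractions of $A$ in a convex $\sigma$-strong neighbourhood of $x$. By Kaplansky's theorem, $x$ is in the weak$^*$ closure of $S$. If $D(S)$ missed the open unit ball, a separating functional would give $\|D^{**}x\|\geq1$.
\end{proof}

\begin{lemma}\label{lem:points}
Let $\psi$ be a pure state of $A$. If $\psi$ is equivalent to $\varphi$, then $\psi_\omega=\varphi_\omega$. Otherwise $\|\psi_\omega-\varphi_\omega\|=2$.
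\end{lemma}
\begin{proof}
The weak limit along $\omega$ of a central sequence in $\CL(H)$ commutes with $A$, and so is a scalar. This proves the first claim. For the second, apply Lemma~\ref{lem:transfer} to $2z-1$, where $z\in A^{**}$ is the central support of $\varphi$.
\end{proof}

For a row $T=(T_1,\ldots,T_m)$ over $\CL(H)$, let $\partial T$ be the supremum of the norms of the rows $([c,T_1],\ldots,[c,T_m])$ for $c\in F(A)_1$. It will matter that the next estimate does not depend on $m$.

\begin{proposition}\label{prop:distance}
We have $\dist(T,M_{1,m}(A))\leq4\,\partial T$. In particular, $A=F(A)'\cap\CL(H)$.
\end{proposition}
\begin{proof}
Let $C\doteq C^*(A,\IK,T_1,\ldots,T_m)$, let $\Pi$ be a unital representation of $C/\IK$ on a separable space $H_\Pi$, and consider the representation $\rho\doteq\id\oplus\Pi$ of $C$. We claim that
\begin{equation}\label{eq:Voic}
\|[R,\rho(T)]\|\leq\partial T\quad\text{for every contraction }R\in\rho(A)'.
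\end{equation}
By Voiculescu's theorem \cite{Voi}, there are unitaries $U_n$ with $U_n^*\rho(y)U_n\to y$ in norm for all $y\in C$. The contractions $x_n\doteq U_n^*RU_n\in\CL(H)$ satisfy $\nu(x_n)\to0$ and $\|[x_n,T]\|\to\|[R,\rho(T)]\|$. As the norm is strongly lower semicontinuous, Lemma~\ref{lem:transfer} gives $c_n\in A_1$ with $\nu(c_n)\to0$ and $\|[c_n,T]\|>\|[x_n,T]\|-1/n$. This proves \eqref{eq:Voic}.

Let $d\doteq\dist(T,M_{1,m}(A+\IK))$. By the Hahn--Banach theorem in $M_m(C/\IK)$, we can choose $\Pi$ and vectors $\zeta\in H_\Pi^m$, $\theta\in H_\Pi$ of norm at most one such that $\langle\Pi(T)\zeta,\theta\rangle=d$ and all components of $\zeta$ are orthogonal to $\Pi(A)\theta$. Taking for $R$ the projection onto the closure of $\Pi(A)\theta$, we get $d\leq\partial T$.

For a row $k$ of compact operators, apply \eqref{eq:Voic} with $\Pi$ the quotient map $A+\IK\to A\subset\CL(H)$ and $R$ the flip on $H\oplus H$. This gives $\|k\|\leq\partial k$. Hence, if $T=a+k+t$ with $a\in M_{1,m}(A)$ and $k$ compact, then
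\[\|T-a\|\leq\partial k+\|t\|\leq\partial T+3\|t\|.\]
Since $\|t\|$ can be taken arbitrarily close to $d$, we are done.
\end{proof}

\begin{corollary}\label{cor:faithful}
Two $B$--$A$ equivalence bimodules $X,Y$ with $\sigma_X=\sigma_Y$ are isomorphic. In particular, an automorphism of $A$ that acts trivially on $F(A)$ is inner.
\end{corollary}
\begin{proof}
The representation of $B$ on $H'\doteq X\otimes_AH$ is irreducible, and $X$ embeds in $\CL(H,H')$ with $\sigma_X(c)x=xc$. So the vector states of $H'$ induce the state $\varphi_\omega\circ\sigma_X^{-1}$ on $F(B)$. By Lemma~\ref{lem:points}, we may identify $Y\otimes_AH$ with $H'$. Then $X^*Y$ commutes with $F(A)$, so $X^*Y\subset A$. As $XX^*$ spans $B$, we get $Y\subset X$, and $X=Y$ by symmetry.
\end{proof}

The statement about automorphisms is well known, see for instance \cite[Theorem~3.1]{Sz}. Note also that $X$ implements $\Phi$ if and only if $\sigma_X\alpha=\beta\sigma_X$ for all $(\alpha,\beta)\in E_\Phi$.

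\subsection{An irreducible representation}
Choose a positive contraction $e\in A$ such that $1-e$ is a strictly positive element of $\{a\in A\mid a\xi=a^*\xi=0\}$. Then $e\xi=\xi$, and the powers of $e$ excise $\varphi$, see \cite{AAP}:
\[\lim_{j\to\infty}\|e^j(a-\varphi(a))e^j\|=0\quad\text{for all }a\in A.\]
In particular, $e^j$ converges strongly to the projection $p_\xi$ onto $\C\xi$. Put
\[K\doteq\{\zeta\in H_\omega\mid e\zeta=\zeta\}.\]
This subspace contains $\xi$ and is invariant under $F(A)$. Let $Q_n\in\CL(H)$ be the spectral projection of $e$ for $(1-1/n,1]$. It has infinite rank because $A\cap\IK=0$, and $\prod_\omega Q_nH\subset K$. So $K$ is infinite-dimensional.

By excision, $a\xi\otimes\zeta\mapsto a\zeta$ defines an isometry $J\colon H\otimes K\to H_\omega$ with $aJ=J(a\otimes1)$ for $a\in A$. Suppose that $x\in\CL(H)_\omega$ satisfies $ex=x=xe$, so that it is supported on $K$. Since $A\xi=H$, every finite rank operator on $H$ has the form $t=\sum_ib_ip_\xi b_i'$ with $b_i,b_i'\in A$. We put
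\[t\boxtimes x\doteq\sum_ib_ixb_i'=J(t\otimes x|_K)J^*.\]
The second expression shows that $t\mapsto t\boxtimes x$ is a well-defined $A$-bimodule map with $\|t\boxtimes x\|=\|t\|\,\|x\|$. It also shows that $t\boxtimes x$ agrees with $x$ on $K$ if $t\xi=\xi$.

Recall that the usual construction of quasi-central approximate units provides positive contractions $k\in\CL(H)$ of finite rank, with $\nu(k)$ arbitrarily small, that are the identity on a prescribed finite-dimensional subspace.

\begin{proposition}\label{prop:irreducible}
\begin{enumerate}[(i)]
\item Let $P=(P_n)$ be a sequence of finite rank projections with $eP=P$, and let $u=(u_n)$, where $u_n$ is a unitary of $P_nH$. Then there is $c\in F(A)_1$ with $cP=uP$.
\item Every unit vector of $K$ is of the form $c\xi$ with $c\in F(A)_1$. The representation of $F(A)$ on $K$ is irreducible and faithful.
\end{enumerate}
In particular, $F(A)$ is primitive and $\varphi_\omega$ is pure.
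\end{proposition}
\begin{proof}
(i) Let $\eps>0$, and choose a finite rank contraction $k$ with $k\xi=\xi$ and $\nu(k)<\eps$. Then $y\doteq k\boxtimes uP$ is a contraction with $\nu(y)<\eps$ and $yP=uP$. Applying Lemma~\ref{lem:transfer} to each term of a representing sequence, we obtain a contraction in $A_\omega$ with the same two properties. A diagonal argument in $\eps$ gives $c$.

(ii) Every finite orthonormal system in $K$ lifts to a sequence of orthonormal systems in $H$. So (i) shows that any unit vector of $K$ can be mapped to any other by an element of $F(A)_1$. For faithfulness, let $c\in F(A)$. We have $\|ce^j\|=\|c\|$ by \eqref{eq:cross}, and $\|(1-e)e^j\|\to0$. A diagonal argument thus gives $\zeta\in K$ with $\|\zeta\|\leq1$ and $\|c\zeta\|=\|c\|$.
\end{proof}

\section{Local isomorphisms of central sequence algebras}\label{sec:local}
Throughout this section, $\sigma\colon F(A)\to F(B)$ is a local isomorphism, given by a map $s$. We first find the irreducible representation of $B$ that corresponds to $H$. The bimodule will consist of the operators between the two Hilbert spaces that intertwine $\sigma$.

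\begin{proposition}\label{prop:matching}
There is a pure state $\psi$ of $B$ with $\psi_\omega\circ\sigma=\varphi_\omega$.
\end{proposition}
\begin{proof}
There is a decreasing sequence $\delta_n>0$ such that
\begin{equation}\label{eq:almost mult}
\bigl|\,\|s(a)s(b)-s(c)\|-\|ab-c\|\,\bigr|<2^{-n}
\end{equation}
whenever $a,b,c\in A_1$ satisfy $\nu(a),\nu(b),\nu(c)<\delta_n$. Otherwise we would obtain central sequences contradicting the fact that $\sigma$ is an isometric homomorphism. Choose positive finite rank contractions $k_n$ with $k_n\xi=\xi$, $k_nk_{n+1}=k_n$ and $\nu(k_n)<\delta_n$.

The element $x\doteq(e^j)_j\in A_\omega$ has norm one and satisfies $ex=x=xe$. By its definition, $k_n\boxtimes x$ is represented by elements $y_n(j)\in A$ of norm one that converge strongly to $k_n$ as $j\to\omega$. We choose indices $j_1,j_2,\ldots$ recursively so that the elements $y_{n,N}\doteq y_n(j_N)$ and $d_n\doteq y_{n,n}$ satisfy
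\begin{gather*}
\nu(y_{n,N})<\delta_n,\qquad\|a_iy_{n,N}\|<\|a_ik_n\|+1/N\qquad(i,n\leq N),\\
\|d_Nk_{N+1}-k_N\|<2^{-N},\qquad\|d_ny_{n+1,N}-y_{n,N}\|<2^{-n}\quad(n<N).
\end{gather*}
Each condition holds for $\omega$-almost every choice of $j_N$. For the last one, the reason is that $\|(d_nk_{n+1}-k_n)\boxtimes x\|<2^{-n}$ was arranged at stage $n$.

Fix $n\geq4$, and put $D_N\doteq s(d_n)s(d_{n+1})\cdots s(d_N)$ for $N\geq n$. Telescoping with \eqref{eq:almost mult} gives
\[\|D_N-s(y_{n,N})\|<2^{2-n},\quad\text{and hence}\quad\|D_N\|\geq1-2^{3-n}.\]
The sequence $D_ND_N^*$ is decreasing. So its limit is an upper semicontinuous affine function on the state space of $B$, with maximum $\lim_N\|D_N\|^2\geq1-2^{4-n}$. The maximum is attained at a pure state $\psi_n$. Its GNS vector $\eta_n$ satisfies $\|\eta_n-D_ND_N^*\eta_n\|\leq2^{2-n/2}$ for all $N$. If $a\in A_1$ and $\nu(a)<\delta_n$, it follows that
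\[\|s(a)\eta_n\|\leq2^{2-n/2}+\limsup_N\|s(a)D_N\|\leq\eps_n+\|ak_n\|,\]
where $\eps_n\doteq2^{2-n/2}+2^{3-n}$.

Let $c\in F(A)_1$ satisfy $c\xi=0$. Then $c$ vanishes on $A\xi=H$, so $ck_n=0$. Therefore the state $\chi_n\doteq(\psi_n)_\omega\circ\sigma$ satisfies $\chi_n(c^*c)\leq\eps_n^2$. Letting $c$ run through an approximate unit of the left kernel of $\varphi_\omega$, we see that $\chi_n$ gives mass at least $1-\eps_n^2$ to the support of $\varphi_\omega$. This support is a minimal projection of $F(A)^{**}$, so $\|\chi_n-\varphi_\omega\|\to0$. By Lemma~\ref{lem:points}, any two of the $\chi_n$ are equal or at distance $2$. Thus $\chi_n=\varphi_\omega$ for large $n$.
\end{proof}

Since $s$ need not be linear, we need a way of linearizing maps between Hilbert spaces with bounds that do not depend on the dimension.

\begin{lemma}\label{lem:linearize}
For every $\eps>0$ there is $\delta>0$ with the following property. Let $L,H'$ be Hilbert spaces with $\dim L=\infty$, and let $f$ map the unit sphere of $L$ to the unit ball of $H'$. Suppose that
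\begin{enumerate}[(a)]
\item $|\langle f(\zeta),f(\zeta')\rangle-\langle\zeta,\zeta'\rangle|\leq\delta$ for all $\zeta,\zeta'$; and
\item for every unitary $u$ of a finite-dimensional subspace $L_0\subset L$, there is a contraction $T_u\in\CL(H')$ with $\|T_uf(\zeta)-f(u\zeta)\|\leq\delta$ for all unit vectors $\zeta\in L_0$.
\end{enumerate}
Then there is a linear contraction $W\colon L\to H'$ with $\|W\zeta-f(\zeta)\|\leq\eps$ for all unit vectors $\zeta$.
\end{lemma}
\begin{proof}
By weak compactness, it suffices to construct $W$ on a subspace $L_0=\C^N$ with $N\geq10$. Let $S\subset\R^N$ be the real unit sphere. By (a), $\|f(\zeta)-f(\zeta')\|\leq\|\zeta-\zeta'\|+2\sqrt\delta$. We compose $f|_S$ and $u\mapsto T_u$ with Borel maps of $S$ and of the orthogonal group $O(N)$ onto fine finite nets. This gives finitely valued Borel maps $f'$ and $u\mapsto T'_u$ that satisfy (a) and (b) on $S$ and $O(N)$ with a constant $\delta'=O(\sqrt\delta)$, and such that $\|f'-f\|\leq\delta'$ on $S$.

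Define $G\colon S\to L^2(O(N),H')$ and a linear contraction $R\colon H'\to L^2(O(N),H')$ by
\[G(\zeta)(u)\doteq f'(u\zeta),\qquad(R\theta)(u)\doteq T'_u\theta.\]
Then $\|Rf'(\zeta)-G(\zeta)\|\leq\delta'$. The map $G$ is equivariant for right translation. Hence $\langle G(\zeta),G(\zeta')\rangle=\kappa(\langle\zeta,\zeta'\rangle)$ for a continuous real function $\kappa$, which satisfies $\kappa(1)\leq1$ and $|\kappa(t)-t|\leq\delta'$.

By Schoenberg's theorem \cite{Sch}, the continuous functions that give positive definite kernels on $S$ are exactly the sums $\sum_{k\geq0}\lambda_kP_k$ with summable $\lambda_k\geq0$, where
\[P_k(t)=\int_{S^{N-2}}\bigl(t+ix_1\sqrt{1-t^2}\bigr)^k\,dx\]
are the normalized Gegenbauer polynomials. Write $\kappa$ in this form, so that $\sum_k\lambda_k\leq1$. For $k\geq2$ we have $|P_k(\frac12)|\leq\frac14+\frac{3}{4(N-1)}\leq\frac13$. Evaluating the odd part of $\kappa$ at $\frac12$ gives
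\[\tfrac12-\delta'\leq\tfrac12\lambda_1+\tfrac13(1-\lambda_1),\quad\text{that is,}\quad\lambda_1\geq1-6\delta'.\]
As $\kappa(t)-\lambda_1t$ gives a positive definite kernel, there is a linear contraction $\Lambda\colon L^2(O(N),H')\to\C^N$ with $\Lambda G(\zeta)=\sqrt{\lambda_1}\,\zeta$. Put $W\doteq(\Lambda R)^*$. For $\zeta\in S$ we get ${\rm Re}\langle f'(\zeta),W\zeta\rangle\geq1-7\delta'$, so $\|W\zeta-f'(\zeta)\|^2\leq14\delta'$.

Finally, any unit vector of $\C^N$ has the form $\zeta=t_1\zeta_1+it_2\zeta_2$ with $\zeta_1,\zeta_2\in S$ and $t_1,t_2\in[0,1]$. Expanding the square and using (a), we find $\|f(\zeta)-t_1f(\zeta_1)-it_2f(\zeta_2)\|^2\leq9\delta$. This completes the proof.
\end{proof}

Let $B\subset\CL(H')$ be the GNS representation of the state $\psi$ from Proposition~\ref{prop:matching}, with cyclic vector $\eta$. For an operator $T\colon H\to(H')^m$, define the seminorm
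\[\partial_\sigma T\doteq\sup\{\|(\sigma(c)\otimes1_m)T-Tc\|\mid c\in F(A)_1\}\leq2\|T\|.\]

\begin{lemma}\label{lem:approximate}
Let $\eps>0$. There is a contraction $T\colon H\to H'$ with $\|T\|>\frac12$ and $\partial_\sigma T<\eps$. There are also $m\in\N$ and a contraction $Z\colon H\to(H')^m$ with $\|Z^*Z-1\|<\eps$ and $\partial_\sigma Z<\eps$.
\end{lemma}
\begin{proof}
The formula $V(c\xi)\doteq\sigma(c)\eta$ defines an isometry $V\colon K\to H'_\omega$ with $Vc=\sigma(c)V$ for $c\in F(A)$. For a unit vector $\zeta\in Q_nH$, choose $c\in A_1$ that minimizes $\nu(c)+\|c\xi-\zeta\|$ up to $1/n$, and put $f_n(\zeta)\doteq s(c)\eta$. By Proposition~\ref{prop:irreducible}~(ii),
\[V((\zeta_n)_n)=(f_n(\zeta_n))_n\quad\text{for all unit vectors }\zeta_n\in Q_nH.\]

For each $\delta>0$, $\omega$-almost every $f_n$ satisfies the hypotheses of Lemma~\ref{lem:linearize}. Indeed, counterexamples to (a) would contradict the fact that $V$ is an isometry. Suppose that $u_n$ are counterexamples to (b), acting on subspaces $P_nH\subset Q_nH$. Take $c=(c_n)$ as in Proposition~\ref{prop:irreducible}~(i). Then $\sigma(c)V\zeta=Vu\zeta$ for all $\zeta\in\prod_\omega P_nH$, so $T_{u_n}=s(c_n)$ works for $\omega$-almost all $n$, a contradiction.

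We thus obtain linear contractions $W_n=W_nQ_n\colon H\to H'$ such that $W\doteq(W_n)$ agrees with $V$ on $\prod_\omega Q_nH$. In particular, $\lim_\omega\|W_n^*W_n-Q_n\|=0$.

Choose positive contractions $e_n,e_n'\in C^*(e)$ with $Q_ne_n=e_n$ and $e_ne_n'=e_n'\neq0$, and put $T_n\doteq W_ne_n$. Then $\lim_\omega\|T_n\|=1$. We claim that $\lim_\omega\partial_\sigma T_n=0$. By locality, for each $n$ there is $c_n\in A_1$ with
\[\nu(c_n)<\tfrac1n,\quad\|[c_n,e_n]\|<\tfrac1n,\quad\|s(c_n)T_n-T_nc_n\|>\partial_\sigma T_n-\tfrac1n.\]
The element $c\doteq(c_n)\in F(A)$ commutes with $\tilde e\doteq(e_n)$, whose range lies in $\prod_\omega Q_nH$. Hence
\[\sigma(c)W\tilde e=\sigma(c)V\tilde e=Vc\tilde e=V\tilde ec=W\tilde ec,\]
which proves the claim.

Since $A$ is simple, for each $n$ there are $b_1,\ldots,b_m\in A$ such that the column $y\doteq(e_n'b_i)_i$ is an isometry. Its entries commute with $F(A)$. So $Z_n\doteq(T_n\otimes1_m)y$ satisfies $\partial_\sigma Z_n\leq\partial_\sigma T_n$ and $\|Z_n^*Z_n-1\|\leq\|W_n^*W_n-Q_n\|$. Now take $T=T_n$ and $Z=Z_n$ for a suitable $n$.
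\end{proof}

\begin{thm}\label{thm:local}
Every local isomorphism $\sigma\colon F(A)\to F(B)$ equals $\sigma_X$ for a $B$--$A$ equivalence bimodule $X$, which is unique up to isomorphism.
\end{thm}
\begin{proof}
Let $X\doteq\{T\in\CL(H,H')\mid\partial_\sigma T=0\}$. This is a closed $B$--$A$ bimodule. Proposition~\ref{prop:distance}, applied to $A$ and to $B$, shows that $X^*X\subset A$ and $XX^*\subset B$. If $X\neq0$, then by simplicity it is an equivalence bimodule, and $\sigma=\sigma_X$. Uniqueness is Corollary~\ref{cor:faithful}.

To find a non-zero element, suppose that $T\colon H\to H'$ satisfies $\|T\|\leq2$ and $\partial_\sigma T\leq\eps$, where $0<\eps\leq\frac1{100}$. Take $Z$ from Lemma~\ref{lem:approximate} with tolerance $\eps/10$. The row $TZ^*$ over $\CL(H')$ satisfies $\partial(TZ^*)\leq\partial_\sigma T+2\,\partial_\sigma Z\leq\frac65\eps$. By Proposition~\ref{prop:distance}, there is a row $b$ over $B$ with $\|TZ^*-b\|\leq5\eps$. Then $T'\doteq bZ$ satisfies
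\[\|T-T'\|\leq\|T-TZ^*Z\|+5\eps\leq6\eps,\qquad\partial_\sigma T'\leq\|b\|\,\partial_\sigma Z\leq\eps/2.\]
Start with a contraction $T$ with $\|T\|>\frac12$ and $\partial_\sigma T\leq\frac1{100}$, and iterate this correction. The iterates converge to an element of $X$ within $\frac{12}{100}$ of $T$.
\end{proof}

\section{Borel isomorphisms of outer automorphism groups}\label{sec:Borel}
Let $\Phi\colon\Out(A)\to\Out(B)$ be a Borel isomorphism. Its graph $E\doteq E_\Phi$ is a standard Borel group that contains $\Inn(A)\times\Inn(B)$. We use Baire category to define convergence in $E$, in the spirit of the Mackey--Weil construction of a topology from a measure class. This will match the central sequences of $A$ with those of $B$.

Each fibre of $E\to\Aut(A)$ is a coset of $\Inn(B)$, and so carries a $\sigma$-ideal of meagre sets. These ideals are Borel on Borel: by \cite[16.1]{Kec} the relevant sets are both analytic and coanalytic, as meagreness can be tested with some or with every base point of the coset. The large section uniformization theorem \cite[18.6]{Kec} therefore gives a Borel map $f\colon\Aut(A)\to\Aut(B)$ that lifts $\Phi$. Let $\tau_A$ be the Polish topology on $E$ transported along the Borel isomorphism
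\[\Aut(A)\times\Inn(B)\to E,\qquad(\alpha,\iota)\mapsto(\alpha,\iota f(\alpha)).\]
Define $\tau_B$ by exchanging the roles of $A$ and $B$. These need not be group topologies.

\begin{lemma}\label{lem:generic}
The topologies $\tau_A$ and $\tau_B$ have the same meagre sets, and these are preserved by left and right translations. There is a comeagre set $C\subset E$ on which the two topologies agree, and such that $(x,y,z)\mapsto xy^{-1}z$ is continuous on $\{(x,y,z)\in C^3\mid xy^{-1}z\in C\}$.
\end{lemma}
\begin{proof}
In the coordinates $(\alpha,\iota)$, a translation is a Borel map that acts by a homeomorphism on the base and by homeomorphisms on the fibres. So it preserves $\tau_A$-meagre sets, by the Kuratowski--Ulam theorem. The same holds for $\tau_B$.

Let $S$ be a $\tau_A$-meagre Borel set. All vertical sections of $\{(x,y)\mid xy\in S\}\subset(E,\tau_B)\times(E,\tau_A)$ are meagre. Hence some horizontal section $Sy^{-1}$ is $\tau_B$-meagre, and so is $S$. By symmetry, the meagre sets coincide. Since a Borel map is continuous on a comeagre set, the two topologies agree on a comeagre set $C_0$.

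Give $E$ the topology $\tau_A$. The bijections $(x,t)\mapsto(x,xt)$ and $(x,t)\mapsto(xt,t)$ preserve the meagre subsets of $E^2$. So there is a comeagre set $R\subset E^2$ such that, for $(x,t)\in R$, each of $x$, $t$, $xt$ is a continuous function of the other two. Let $C$ be the set of $x\in C_0$ whose section $R_x$ is comeagre.

Suppose that $x_n\to x_\infty$, $y_n\to y_\infty$ and $z_n\to z_\infty$ in $C$, and that $w_n\doteq x_ny_n^{-1}z_n\in C$ for all $n\leq\infty$. Choose $t\in E$ such that, with $t_n\doteq y_n^{-1}z_nt$, the pairs
\[(z_n,t),\quad(y_n,t_n),\quad(x_n,t_n),\quad(w_n,t)\]
lie in $R$ for all $n\leq\infty$. Comeagrely many $t$ will do. Using these four pairs in turn, we see that $z_nt=y_nt_n$, then $t_n$, then $x_nt_n=w_nt$, and finally $w_n$ converge to their values at $n=\infty$.
\end{proof}

Call a sequence $(x_n)$ in $E$ \emph{null} if $\lim_\omega x_ny=y$ for some $y\in C$ with $x_ny\in C$ for all $n$. Apply Lemma~\ref{lem:generic} to the identities
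\begin{gather*}
x_ny'=(x_ny)y^{-1}y',\qquad x_n{x_n'}^{-1}y=(x_ny)(x_n'y)^{-1}y,\\
(xx_nx^{-1})(xy)=(xy)y^{-1}(x_ny).
\end{gather*}
The first shows that the definition does not depend on $y$. With $y$ chosen generically, the other two show that the null sequences form a group, which is normalized by $E$.

\begin{proposition}\label{prop:unitary groups}
There is an isomorphism of topological groups $\phi\colon\CU(F(A))/\IT\to\CU(F(B))/\IT$ with $\phi\alpha=\beta\phi$ for all $(\alpha,\beta)\in E$. Moreover, there is a map $v\colon\CU(A)\to\CU(B)$ such that $\phi$ sends the class of $(u_n)$ to the class of $(v(u_n))$.
\end{proposition}
\begin{proof}
Write $(u_n)\sim(v_n)$ if the sequence $(\Ad u_n,\Ad v_n)$ is null. The definitions of $\tau_A$ and $\tau_B$ show the following. If $(u_n)\sim(v_n)$, then both sequences are central. Moreover, $(1)\sim(v_n)$ if and only if $\lim_\omega\dist(v_n,\IT)=0$, and $(u_n)\sim(1)$ if and only if $\lim_\omega\dist(u_n,\IT)=0$.

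Choose countable dense subgroups $\Gamma_A\subset\CU(A)$ and $\Gamma_B\subset\CU(B)$. Fix $y\in C$ such that $(\Ad u,\Ad w)y\in C$ for all $u\in\Gamma_A$ and $w\in\Gamma_B$. For $u\in\IT$, put $u'\doteq1$ and $v(u)\doteq1$. For any other unitary $u$ we have $\nu(u)>0$. In this case choose $u'\in\Gamma_A$ with $\|u-u'\|<\nu(u)$. Then choose $v(u)\in\Gamma_B$ so that the $\Inn(B)$-coordinates of $(\Ad u',\Ad v(u))y$ and $y$ are within $\nu(u)$ of each other.

If $(u_n)$ is central, then $(u_n')\sim(v(u_n))$ by construction, and hence $(u_n)\sim(v(u_n))$. By symmetry, every central sequence in $\CU(B)$ is also related to one in $\CU(A)$. Therefore $\sim$ is the graph of a group isomorphism $\phi$. It is equivariant because $E$ normalizes the null sequences.

If $\phi$ were discontinuous at the identity, there would be unitaries $u_n\in A$ with $\dist(u_n,\IT)\to0$ and $\inf_n\dist(v(u_n),\IT)>0$. This contradicts $\phi(1)=1$. The same argument applies to $\phi^{-1}$.
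\end{proof}

We use the following theorem of Bre\v{s}ar \cite[Theorem~2]{Bre}. Let $M,N$ be unital, centrally closed, prime complex algebras, neither of which satisfies the standard polynomial identity of degree four. If $\theta\colon M\to N$ is a linear bijection with $[\theta(x^2),\theta(x)]=0$ for all $x$, then there are $\lambda\in\C\setminus\{0\}$ and an isomorphism or anti-isomorphism $\sigma_0\colon M\to N$ such that $\theta-\lambda\sigma_0$ is scalar-valued. Prime $C^*$-algebras are centrally closed \cite[Corollary~2.4]{Ara}. So the theorem applies to $F(A)$ and $F(B)$, by Proposition~\ref{prop:irreducible}.

\begin{proposition}\label{prop:sigma}
After possibly replacing $B$ by $\overline B$, there is a local isomorphism $\sigma\colon F(A)\to F(B)$ with $\sigma\alpha=\beta\sigma$ for all $(\alpha,\beta)\in E$.
\end{proposition}
\begin{proof}
As a topological isomorphism of Banach--Lie groups, $\phi$ induces an isomorphism of their Lie algebras. Lifting and complexifying it, we get a unital $*$-preserving linear bijection $\theta\colon F(A)\to F(B)$ with
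\[\phi(\IT e^{ih})=\IT e^{i\theta(h)}\ \text{ for }h=h^*,\qquad\theta([x,y])-[\theta(x),\theta(y)]\in\C.\]
A commutator in a Banach algebra is never a non-zero scalar. Hence $[\theta(x^2),\theta(x)]=0$, and Bre\v{s}ar's theorem gives $\lambda$ and $\sigma_0$. For the same reason, the commutator identity forces $\lambda=1$ if $\sigma_0$ is an isomorphism, and $\lambda=-1$ otherwise.

For $h=h^*$, the element $\sigma_0(h)\in\lambda\theta(h)+\C$ has real spectrum, so it is self-adjoint. Put $\sigma\doteq\sigma_0$ in the first case and $\sigma(x)\doteq\sigma_0(x^*)$ in the second. In the second case we replace $B$ by $\overline B$, which changes neither $\phi$ nor $v$. Now $\sigma$ is a $*$-isomorphism, and $\phi(\IT e^{ih})=\IT e^{i\sigma(h)}$. Equivariance of $\sigma$ follows from that of $\phi$ and Remark~\ref{rem:log}.

It remains to prove locality. Let $h\in A_1$ be self-adjoint. If the spectrum of $v(e^{ih})$ lies in an arc of length $3$, let $s_0(h)\in B$ be the self-adjoint element $k$ with $e^{ik}\in\IT v(e^{ih})$ whose spectrum has diameter at most $3$ and the same maximum as the spectrum of $h$. Otherwise put $s_0(h)\doteq0$.

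If $h=(h_n)$ is a central sequence of self-adjoint contractions, then $(v(e^{ih_n}))\in\IT e^{i\sigma(h)}$. So the first case occurs for $\omega$-almost all $n$, and $(s_0(h_n))=\sigma(h)$ by Remark~\ref{rem:log}. Thus $\sigma$ is given by the map $c\mapsto s_0({\rm Re}\,c)+is_0({\rm Im}\,c)$, followed by the radial retraction onto $B_1$.
\end{proof}

\begin{lemma}\label{lem:unique}
Let $\rho$ be a local isomorphism of $F(A)$ onto $F(A)$ or $F(\overline A)$ that commutes with the action of $\Aut(A)$. Then the first case occurs, and $\rho=\id$. In particular, $\Out(A)$ has trivial centre.
\end{lemma}
\begin{proof}
Let $\rho$ be given by $s$. We claim that $\rho(ucu^*)=u\rho(c)u^*$ for all $u\in\CU(F(A))$ and $c\in F(A)_1$. If not, we can extract from representing sequences a fast sequence $(u_n)$ and a central sequence $(c_n)$ with
\[\inf_n\|s(u_nc_nu_n^*)-u_ns(c_n)u_n^*\|>0,\]
such that $u_m$ commutes with $c_n$ and $s(c_n)$ up to $4^{-\max(m,n)}$ whenever $m\neq n$. Then $\gamma_\N$ acts on both $(c_n)$ and $(s(c_n))$ as conjugation by $(u_n)$. So it does not commute with $\rho$, a contradiction.

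As $F(A)$ has trivial centre, the claim gives $\rho(u)\in\IT u$ for every unitary $u$. If $\rho$ is linear, then $\rho=\id$ by Remark~\ref{rem:log}. If it is conjugate-linear, that remark gives $\rho(h)+h\in\R$ for all self-adjoint $h$. Then $\rho(h^2)=\rho(h)^2$ implies $h^2\in\R h+\R$ for all such $h$, which is impossible in an infinite-dimensional $C^*$-algebra. The last assertion follows from Corollary~\ref{cor:faithful}.
\end{proof}

\begin{thm}\label{thm:Borel}
Let $A$ and $B$ be unital, separable, simple, infinite-dimensional $C^*$-algebras. An isomorphism $\Phi\colon\Out(A)\to\Out(B)$ is Borel if and only if it is implemented by a $B$--$A$ or a $\overline B$--$A$ equivalence bimodule. Only one of the two cases occurs for a given $\Phi$, and the bimodule is unique up to isomorphism. In particular, if there is a Borel isomorphism, then $A\otimes\IK$ is isomorphic to $B\otimes\IK$ or to $B^{\rm op}\otimes\IK$.
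\end{thm}
\begin{proof}
If $\Phi$ is Borel, then Proposition~\ref{prop:sigma} and Theorem~\ref{thm:local} give $X$ with $\sigma_X\alpha=\beta\sigma_X$ for all $(\alpha,\beta)\in E_\Phi$. So $X$ implements $\Phi$, by Corollary~\ref{cor:faithful}. If $Y$ also implements $\Phi$, apply Lemma~\ref{lem:unique} to $\sigma_X^{-1}\sigma_Y$, and then Corollary~\ref{cor:faithful}.

Conversely, suppose that $X$ implements $\Phi$, and let $s$ be the continuous map that gives $\sigma_X$ in Section~\ref{sec:prelim}. Then $(\alpha,\beta)\in E_\Phi$ if and only if
\[\lim_{k\to\infty}\sup\{\|s(\alpha(a_i))-\beta(s(a_i))\|\mid\nu(a_i)<1/k\}=0,\]
which is a Borel condition. The last assertion follows from \cite{BGR}.
\end{proof}

\section{Abstract isomorphisms}\label{sec:abstract}
\subsection{Double centralizers}
We write $\Cent(\mathcal S)$ for the centralizer of a subset $\mathcal S$ in $\Out(A)$. Our first goal is to locate certain infinite products by means of centralizers alone.

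\begin{definition}
A \emph{framed sequence} consists of unitaries $u_n\in A$ and positive elements $r_n\in A$ of norm one such that
\begin{enumerate}[(a)]
\item $u_n$ and $r_n$ commute up to $4^{-n}$ with $a_1,\ldots,a_n$ and with all $u_i,r_i$ for $i<n$; and
\item if $n$ is even, then $\|r_nu_n^lr_n\|\leq1/n$ for $1\leq l\leq n$.
\end{enumerate}
\end{definition}

The framed sequences form a closed subset $\Omega$ of $(\CU(A)\times A)^\N$. Every finite sequence satisfying (a) and (b) can be continued. At an odd step, we may take $r_n=1$ and any unitary $u_n$ with $\nu(u_n)$ small enough. At an even step, Proposition~\ref{prop:irreducible} and Kadison's transitivity theorem give $u\in\CU(F(A))$ such that $\xi,u\xi,\ldots,u^n\xi$ are orthonormal. Excising the pure state $\varphi_\omega$ gives a positive $r\in F(A)$ of norm one with $\|ru^lr\|<1/n$ for $1\leq l\leq n$. We then take suitable terms of representing sequences.

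Fix a framed sequence and disjoint sets $J_1,J_2,\ldots\subset\N$, each containing infinitely many even numbers. For $Z\subset\N$ and $m\geq0$, put
\[J_Z\doteq\bigcup_{i\in Z}J_i,\qquad g_Z\doteq\gamma_{J_Z},\qquad\CG_m\doteq\{[g_Z]\mid Z\subset\N_{>m}\}.\]

\begin{lemma}\label{lem:double}
The group $\bigcap_{m\geq0}\Cent(\Cent(\CG_m))$ is trivial.
\end{lemma}
\begin{proof}
Let $[\alpha]$ lie in the intersection. Let $F_m\subset F(A)$ be the $C^*$-subalgebra given by the central sequences $(c_k)$ with
\[\lim_{k\to\omega}\ \sup_{Z\subset\N_{>m}}\|g_Z(c_k)-c_k\|=0.\]
We first show that $\alpha$ fixes $F_m$ pointwise. Otherwise, by Remark~\ref{rem:log}, there is a unitary $v\in F_m$ with $\alpha(v)\notin\IT v$. Extract from it a fast sequence $(v_n)$ with $\inf_n\dist(\alpha(v_n),\IT v_n)>0$ and $\|g_Z(v_n)-v_n\|<2^{-n}$ for all $Z\subset\N_{>m}$. By Lemma~\ref{lem:fast}~(ii), every $[\gamma_I^v]$ lies in $\Cent(\CG_m)$, and so commutes with $[\alpha]$. This contradicts Lemma~\ref{lem:fast}~(iii).

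Let $\eps>0$. As $\alpha$ fixes $F_0$, there is $\delta>0$ such that, for $b\in A$ with $\|b\|\leq2$,
\begin{equation}\label{eq:uniform}
\nu(b)<4\delta\ \text{ and }\ \sup_{Z\subset\N}\|g_Z(b)-b\|<4\delta\quad\Longrightarrow\quad\|\alpha(b)-b\|<\eps.
\end{equation}
Fix an integer $L>1/\delta$, and let $p,q$ range over the compact space $\{-L,\ldots,L\}^\N$. By Lemma~\ref{lem:fast}~(i), every $c\in A_1$ with sufficiently small $\nu(c)$ satisfies
\[\nu(\gamma_p(c))<\delta,\qquad\|\gamma_p\gamma_q(c)-\gamma_{p+q}(c)\|<\delta\qquad\text{for all }p,q.\]
We show that $\|\alpha(c)-c\|\leq\eps$ for such $c$. It follows that $\alpha$ is trivial on $F(A)$, and so is inner by Corollary~\ref{cor:faithful}.

By uniform continuity, there is $m\geq1$ such that $\|\gamma_p(c)-\gamma_q(c)\|<\delta$ whenever $p$ and $q$ agree outside $\bigcup_{i>m}J_i$. For $j\in\Z^m$, put $c_j\doteq\gamma_{p(j)}(c)$, where $p(j)\doteq\sum_{i\leq m}j_i1_{J_i}$. For $Z\subset\N$, let $z\in\{0,1\}^m$ be the indicator function of $Z\cap\{1,\ldots,m\}$. Then
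\begin{equation}\label{eq:shift c}
\|g_Z(c_j)-c_{j+z}\|<2\delta\quad\text{whenever }\|j\|_\infty<L.
\end{equation}

Next we build a Rokhlin tower indexed by $\Z^m$. By \eqref{eq:cross}, we can choose even numbers $n_i(k)\in J_i$ with $n_i(k)\to\infty$ and $\|r_{n_1(k)}\cdots r_{n_m(k)}\|\to1$ as $k\to\infty$. Put
\[R_j(k)\doteq\prod_{i=1}^mu_{n_i(k)}^{j_i}\,r_{n_i(k)}\,u_{n_i(k)}^{-j_i},\qquad R_j\doteq(R_j(k))_k\in F(A).\]
By the definition of a framed sequence, the $R_j$ are mutually orthogonal positive elements of norm one, and
\begin{equation}\label{eq:shift R}
\lim_{k\to\infty}\ \sup_{Z\subset\N}\|g_Z(R_j(k))-R_{j+z}(k)\|=0.
\end{equation}
In particular, $R_j\in F_m$, so $\alpha(R_j)=R_j$.

Let $\lambda_j\doteq\max(0,1-\|j\|_\infty/L)$ and $b(k)\doteq\sum_j\lambda_jc_jR_j(k)$. For finitely many $x_j\in A$, we have
\[\lim_{k\to\omega}\Bigl\|\sum_jx_jR_j(k)\Bigr\|=\max_j\|x_j\|,\]
uniformly as the $x_j$ range over a compact set. So, for $\omega$-almost all $k$, we have $\|b(k)\|\leq2$ and $\nu(b(k))<4\delta$. Since $|\lambda_{j+z}-\lambda_j|<\delta$, equations \eqref{eq:shift c} and \eqref{eq:shift R} also give $\sup_Z\|g_Z(b(k))-b(k)\|<4\delta$ for $\omega$-almost all $k$.

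By \eqref{eq:uniform}, the class $b\in A_\omega$ satisfies $\|\alpha(b)-b\|\leq\eps$. But $(\alpha(b)-b)R_0=(\alpha(c)-c)R_0^2$. Hence $\|\alpha(c)-c\|\leq\eps$ by \eqref{eq:cross}.
\end{proof}

\subsection{Cohen extensions}
Let $\IP_\kappa$ be the forcing that adds $\kappa$ Cohen reals, where $\kappa$ is uncountable. Separable $C^*$-algebras, Polish spaces and Borel maps are coded by reals, and are interpreted in forcing extensions through their codes. We use the following standard facts about a $\IP_\kappa$-extension $\V_1\subset\V_2$ and a Polish space $P$ coded in $\V_1$. See \cite[Chapter~3]{BJ} for background.
\begin{enumerate}[(C1)]
\item In $\V_2$, every non-meagre Borel subset of $P$ contains a point of $\V_1$.
\item For every real $x\in\V_2$, the model $\V_2$ is a $\IP_\kappa$-extension of $\V_1[x]$. Moreover, every non-meagre Borel subset of $P$ contains a point that is Cohen generic over $\V_1[x]$.
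\item The forcing $\IP_\kappa$ is weakly homogeneous, and its product with a countable poset is equivalent to $\IP_\kappa$. Every name for a point of $P$ is given by a ground model Borel function of countably many coordinates.
\end{enumerate}

\begin{proposition}\label{prop:ground}
Suppose that $A$ is coded in $\V_1$. In $\V_2$, let $\Psi$ be an automorphism of $\Out(A)$ that fixes the class of every automorphism from $\V_1$. Then $\Psi=\id$.
\end{proposition}
\begin{proof}
\emph{Step 1.} Take a framed sequence and a sequence $(J_i)$ as above, both in $\V_1$. We show that $\Psi$ fixes $[g_Z]$ for every $Z\subset\N$ in $\V_2$.

Suppose that $x\in\Out(A)$ commutes with $[g_Z]$ for all $Z\subset\N_{>m}$ in $\V_1$. The set $\mathcal Z$ of all $Z\subset\N_{>m}$ for which $x$ commutes with $[g_Z]$ is Borel, and so is comeagre by (C1). By the usual description of comeagre subsets of the Cantor set, there are $Z_0\subset\N_{>m}$ and a partition of $\N_{>m}$ into finite intervals such that $\mathcal Z$ contains every set that agrees with $Z_0$ on infinitely many intervals.

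For any $Z\subset\N_{>m}$, we can write $1_Z=1_{Z'}+1_{Z''}-1_{Z_0}$, where $Z'$ and $Z''$ agree with $Z_0$ on the even and the odd intervals, respectively. So $Z\in\mathcal Z$ by Lemma~\ref{lem:fast}~(i). Thus $\Cent(\CG_m)$ is the centralizer of a set fixed by $\Psi$. Hence $\Psi$ preserves it, and also preserves $\Cent(\Cent(\CG_m))$.

Now let $Z\subset\N$, and put $Z_m\doteq Z\cap\N_{>m}$. We have $[g_Z]=[g_{Z\setminus Z_m}][g_{Z_m}]$, and the first factor comes from $\V_1$. Therefore
\[[g_Z]^{-1}\Psi[g_Z]=[g_{Z_m}]^{-1}\Psi[g_{Z_m}]\in\Cent(\Cent(\CG_m))\quad\text{for all }m.\]
By Lemma~\ref{lem:double}, $\Psi[g_Z]=[g_Z]$.

\emph{Step 2.} For a framed sequence in $\V_1$, we show that $\Psi$ fixes $[\gamma_I]$ for every set $I\in\V_2$ of odd numbers. Choose in $\V_1$ a partition $(J_i)$ of the even numbers into infinite sets. Put $J_i'\doteq J_i\cup\{2i-1\}$ and $Z\doteq\{i\mid2i-1\in I\}$. Then $[\gamma_I]=[\gamma_{J_Z'}][\gamma_{J_Z}]^{-1}$, and Step~1 applies to both factors.

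\emph{Step 3.} Let $g\in\Aut(A)$, write $\Psi[g]=[g\alpha]$, and suppose that $\alpha$ is outer. By Corollary~\ref{cor:faithful} and Remark~\ref{rem:log}, there are $w\in\CU(F(A))$ and $\eps>0$ with $\dist(\alpha(w),\IT w)>\eps$. For $N\in\N$, consider the pairs of framed sequences, with unitaries $(u_n)$ and $(v_n)$, such that
\begin{equation}\label{eq:guess}
\|g(u_n)-v_n\|<2^{-n}\quad\text{and}\quad\dist(\alpha(u_n),\IT u_n)>\eps
\end{equation}
for some odd $n\geq N$. They form an open subset of $\Omega^2$. It is dense, because at an odd step we may continue with corresponding terms of $w$ and $g(w)$.

By (C1), there is a pair in $\V_1$ that satisfies \eqref{eq:guess} on an infinite set $Y$ of odd numbers. Lemma~\ref{lem:fast}~(ii) gives $[g\gamma_I^ug^{-1}]=[\gamma_I^v]$ for all $I\subset Y$. Applying $\Psi$ and using Step~2, we find that $[\alpha]$ commutes with all these $[\gamma_I^u]$. This contradicts Lemma~\ref{lem:fast}~(iii).
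\end{proof}

\begin{thm}\label{thm:Cohen}
Let $\V$ be a model of ZFC, let $\kappa>2^{\aleph_0}$ be a cardinal of $\V$, and let $G$ be $\IP_\kappa$-generic over $\V$. In $\V[G]$, for all unital, separable, simple, infinite-dimensional $C^*$-algebras $A$ and $B$, every group isomorphism $\Phi\colon\Out(A)\to\Out(B)$ is Borel. It is therefore implemented by a unique $B$--$A$ or $\overline B$--$A$ equivalence bimodule.
\end{thm}
\begin{proof}
After moving countably many coordinates into the ground model, we may assume that $A$ and $B$ are coded in $\V$. Fix a name for $\Phi$ and a condition in $G$ which forces that it is an isomorphism. To each nice name $\dot\alpha$ for an automorphism of $A$, assign a nice name $\dot\beta$ that this condition forces to represent $\Phi[\dot\alpha]$.

Nice names have countable supports, and a set of size $2^{\aleph_0}$ supports only $2^{\aleph_0}$ of them. Closing off in $\omega_1$ steps, we find $I\subset\kappa$ of size at most $2^{\aleph_0}$ such that $\dot\beta$ is supported in $I$ whenever $\dot\alpha$ is. Put $\V_1\doteq\V[G|_I]$. Then $\V_2\doteq\V[G]$ is a $\IP_\kappa$-extension of $\V_1$. Evaluating the names gives a set $E_0\in\V_1$ with $E_0\subset E_\Phi$ whose first projection consists of all automorphisms of $A$ in $\V_1$.

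By Proposition~\ref{prop:ground}, $\Phi$ is the only isomorphism in $\V_2$ whose graph contains $E_0$. By weak homogeneity, the existence and uniqueness of such an isomorphism is forced over $\V_1$ by the trivial condition.

Using (C3), regard $\IP_\kappa$ as adding a Cohen generic point $g\in\Aut(A)$ and $\kappa$ further Cohen reals. A representative for the image of $[g]$ under the unique isomorphism is then forced to be $b(g,r)$. Here $r\in2^\N$ lists countably many of the further coordinates, and $b\colon\Aut(A)\times2^\N\to\Aut(B)$ is a Borel map coded in $\V_1$. By (C2), this applies to every pair $(g,r)\in\V_2$ that is Cohen generic over $\V_1$. So
\[\Phi[g]=[b(g,r)]\quad\text{for all such pairs.}\]

Let $(\alpha,\beta)\in E_\Phi$. If $(g,r)$ is generic over $\V_1[\alpha]$, then so is $(\alpha g,r)$. By (C2), the Borel set
\[\{(g,r)\mid[b(\alpha g,r)]=[\beta\,b(g,r)]\}\]
is therefore comeagre. For a given $\alpha$, it can be comeagre for only one class $[\beta]$. So $E_\Phi$ consists exactly of the pairs for which this set is comeagre, and $E_\Phi$ is Borel by \cite[16.1]{Kec}. Now apply Theorem~\ref{thm:Borel}.
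\end{proof}

\subsection{The continuum hypothesis}
Following the strategy of \cite{PW}, we now construct automorphisms of $\Out(A)$ that are inner on every countable subgroup.

For a countable subgroup $\Gamma\subset\Aut(A)$, consider the group of all $\beta\in\Aut(A)$ that commute with $\Gamma$ modulo $\Inn(A)$. The map
\[\beta\mapsto\bigl((\gamma\beta\gamma^{-1}\beta^{-1},\beta)\bigr)_{\gamma\in\Gamma}\]
identifies it with a closed subgroup of the Polish group $(\Inn(A)\rtimes\Aut(A))^\Gamma$. Let $N(\Gamma)$ be the closure of $\Inn(A)$ in this group. For $\Gamma\subset\Gamma'$, we have a continuous inclusion $N(\Gamma')\subset N(\Gamma)$ with dense image.

\begin{lemma}\label{lem:N outer}
The group $N(\Gamma)$ contains an outer automorphism.
\end{lemma}
\begin{proof}
By Glimm's theorem, $A$ has uncountably many inequivalent pure states. So there is a pure state $\psi$ that is not equivalent to any $\varphi\circ\gamma$ with $\gamma\in\Gamma$. Apply Lemma~\ref{lem:transfer} to the supremum of the central supports of the states $\varphi\circ\gamma$. We get positive contractions $h_n\in A$ with
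\[\nu(h_n)\to0,\quad\gamma(h_n)-h_n\to0\ \ (\gamma\in\Gamma),\quad\varphi(h_n)\to1,\quad\psi(h_n)\to0.\]
Then $\Ad e^{ih_n}$ converges to the identity in $N(\Gamma)$, but not in $\Inn(A)$. By the open mapping theorem for Polish groups, the continuous inclusion $\Inn(A)\to N(\Gamma)$ is not onto.
\end{proof}

\begin{thm}\label{thm:CH}
Assume the continuum hypothesis. For every unital, separable, simple, infinite-dimensional $C^*$-algebra $A$, the group $\Out(A)$ has $2^{\aleph_1}$ automorphisms that are not Borel.
\end{thm}
\begin{proof}
Enumerate $\Aut(A)$ as $(\alpha_\mu)_{\mu<\omega_1}$. For $t\in2^{<\omega_1}$, we construct a countable group $\Gamma_t\subset\Aut(A)$ and $g_t\in\Aut(A)$ such that
\[\Gamma_t\subset\Gamma_{t'}\quad\text{and}\quad g_{t'}\in g_tN(\Gamma_t)\quad\text{whenever $t'$ extends $t$.}\]
We start with the trivial group and the identity.

Suppose that $t$ has length $\mu$. Choose an outer $\beta\in N(\Gamma_t)$, and put $g_{t0}\doteq g_t$ and $g_{t1}\doteq g_t\beta$. By Lemma~\ref{lem:unique}, some $[\gamma]\in\Out(A)$ does not commute with $[\beta]$. Let $\Gamma_{t0}=\Gamma_{t1}$ be generated by $\Gamma_t$, $\gamma$, $\alpha_\mu$ and the two elements $g_{ti}^{-1}\alpha_\mu g_{ti}$.

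If $t$ has limit length, choose a cofinal increasing sequence $(t_n)$ of initial segments, and put $\Gamma_t\doteq\bigcup_n\Gamma_{t_n}$. The cosets $g_{t_n}N(\Gamma_{t_n})$ form a decreasing sequence of Polish spaces, and the inclusions are continuous with dense image. By the Mittag-Leffler theorem for inverse sequences of complete metric spaces, their intersection is non-empty. Choose $g_t$ in it.

Along a branch of length $\omega_1$, the class $[g_t\alpha g_t^{-1}]$ is constant from the moment that $\alpha\in\Gamma_t$. These eventual values define an injective endomorphism of $\Out(A)$. It is onto, because it maps $[g_{ti}^{-1}\alpha_\mu g_{ti}]$ to $[\alpha_\mu]$. Two branches that split at $t$ give different values on the class $[\gamma]$ chosen at $t$. So we have $2^{\aleph_1}$ automorphisms, whereas there are only $\aleph_1$ Borel sets.
\end{proof}

\begin{remark}\label{rem:open}
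Theorem~\ref{thm:CH} produces non-Borel isomorphisms, but it does not produce non-equivalent algebras with isomorphic outer automorphism groups. We do not know whether ZFC alone proves that an abstract isomorphism $\Out(A)\cong\Out(B)$ forces $A$ to be stably isomorphic to $B$ or $B^{\rm op}$. By Theorem~\ref{thm:Cohen}, this statement is consistent, so no counterexample can be constructed in ZFC.
\end{remark}

\section{Cuntz algebras and boundary quotients}\label{sec:boundary}
The boundary quotient $\CQ(S)$ of a countable right LCM semigroup $S$ is universal for isometries subject to relations with integer coefficients, see \cite{BRRW}. So it has a conjugate-linear automorphism $j$ of order two that fixes these isometries, and $\CQ(S)\cong\overline{\CQ(S)}$. Theorem~\ref{thm:Borel} thus takes the following form.

\begin{corollary}\label{cor:boundary}
Suppose that $\CQ(S)$ is simple and infinite-dimensional. If there is a Borel isomorphism $\Out(\CQ(S))\to\Out(B)$, then $B$ is stably isomorphic to $\CQ(S)$.
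\end{corollary}

We can say more for the Cuntz algebras and the integral dynamics of \cite{ACRS}. Let $P\subset\N^\times$ be generated by a non-empty family $\Sigma$ of mutually coprime numbers greater than one, and put $g_\Sigma\doteq\gcd\{p-1\mid p\in\Sigma\}$. Let $\mathcal C$ be the class consisting of
\begin{enumerate}[(a)]
\item the Cuntz algebras $\CO_n$ with $2\leq n<\infty$, for which we put $g\doteq n-1$; and
\item the algebras $\CQ(\Z\rtimes P)$ with $|\Sigma|\leq2$ or $g_\Sigma=1$, for which we put $g\doteq g_\Sigma$.
\end{enumerate}
It contains the $p$-adic ring $C^*$-algebras $\CQ_p$, with $g=p-1$, and $\CQ_\N$, with $g=1$. All its members are unital UCT Kirchberg algebras. For each of them, $K_0$ is the direct sum of a free abelian group and a copy of $\Z/g\Z$ generated by $[1]$, see \cite{Cu2,BOS}.

\begin{corollary}\label{cor:integral}
Two algebras in $\mathcal C$ are isomorphic if and only if there is a Borel isomorphism between their outer automorphism groups. For $A\in\mathcal C$, the group of Borel automorphisms of $\Out(A)$ is $\Pic(A)\rtimes_j\Z/2\Z$. Its quotient by the inner automorphisms is
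\[(\Z/g\Z)^\times\times\Z/2\Z.\]
In the models of Theorem~\ref{thm:Cohen}, the word ``Borel'' can be omitted throughout.
\end{corollary}
\begin{proof}
Within $\mathcal C$, the K-groups determine the class of the unit up to an automorphism of $K_0$. So the first claim follows from Corollary~\ref{cor:boundary} and the Kirchberg--Phillips theorem \cite{Phi}.

Non-zero projections over $A$ with the same $K_0$-class are equivalent \cite{Cu2}. So an element of $\Pic(A)$ that fixes $[1]$ is isomorphic to $A$ as a right module, and hence comes from an automorphism. Thus $\Out(A)$ is the kernel of the action of $\Pic(A)$ on the torsion subgroup $\Z/g\Z$ of $K_0(A)$. By the Kirchberg--Phillips theorem, this action has image $(\Z/g\Z)^\times$.

In particular, $\Out(A)$ is normal in $\Pic(A)\rtimes_j\Z/2\Z$. By Theorem~\ref{thm:Borel}, conjugation identifies the latter group with the group of Borel automorphisms of $\Out(A)$. The quotient by $\Out(A)$ is a direct product because $j$ fixes $[1]$.
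\end{proof}

For $\CO_2$, $\CQ_2$ and $\CQ_\N$, complex conjugation is therefore the only non-trivial Borel automorphism of the outer automorphism group, up to inner ones.

\begin{remark}
Morita equivalence cannot be improved to isomorphism in Theorem~\ref{thm:Borel}. By the argument above, $\Out(\CO_\infty)$ and $\Out(M_2(\CO_\infty))$ are the stabilizers in $\Pic(\CO_\infty)$ of the classes $1$ and $2$ in $K_0(\CO_\infty)=\Z$. These stabilizers coincide, although the two algebras are not isomorphic.
\end{remark}

\end{document}
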